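\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\F{\mathbf F}\def\B{\mathbf B}
\def\O{\mathscr O}\def\L{\mathbb L}\def\H{\mathbb H}\def\BB{\mathbb B}
\def\ainf{\mathbf A_{\rm inf}}\def\Ainf{\mathbb A_{\rm inf}}
\def\rg{{\rm R}\Gamma}\def\urg{\underline{{\rm R}\Gamma}}
\def\RHom{{\rm RHom}}\def\colim{\operatorname*{colim}}
\def\sC{\mathscr C}\def\sD{\mathscr D}\def\sE{\mathscr E}\def\sG{\mathscr G}
\def\sH{\mathscr H}\def\sK{\mathscr K}\def\sP{\mathscr P}\def\sR{\mathscr R}
\def\sS{\mathscr S}\def\sY{\mathscr Y}
\def\Kc{K^{\rm cont}}\def\KK{\mathbf K}\def\FF{X_{\rm FF}}
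\def\ind{\operatorname{ind}}\def\rk{\operatorname{rk}}
\def\Nuc{{\rm Nuc}}\def\dr{{\rm dR}}\def\fin{{\rm fin}}

\begin{document}
\title[The Euler characteristic of a $p$-adic local system]
{The Euler characteristic of a $p$-adic local system on a proper analytic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pro-\'etale cohomology groups of a $\Q_p$-local system on a proper $p$-adic analytic variety are Banach--Colmez spaces. Each has a dimension, which counts copies of $C$, and a height, which counts copies of $\Q_p$. The alternating sum of the heights was computed by Hansen. We prove that the alternating sum of the dimensions is always $0$. The local system need not have a lattice or be de Rham, and the variety need not be algebraic or smooth. In particular, in smooth proper families the determinant of cohomology is a local system, although the cohomology is infinite dimensional. The proof localizes the problem on the Berkovich space by means of continuous $K$-theory, and uses the Hyodo--Kato comparison theorem for non-proper varieties. As a complement, we give a pro-\'etale--to--de Rham comparison theorem valid for all smooth rigid analytic varieties.
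\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix a complete discretely valued field $K$ of characteristic $0$ whose residue field is perfect, countable and of characteristic $p$. Let $C$ be its completed algebraic closure; for example, $C=\mathbf C_p$.

\subsection{Constant coefficients}
A Banach--Colmez space \cite{Col} (a BC for short) is built from finitely many copies of $C$ and of $\Q_p$. It has a Dimension ${\rm Dim}=(\dim,{\rm ht})\in\mathbf N\times\Z$, which is additive in exact sequences, with ${\rm Dim}\,C=(1,0)$ and ${\rm Dim}\,\Q_p=(0,1)$.

Colmez and Nizio{\l} \cite{CN} based the Hodge theory of $p$-adic analytic varieties on these two integers. For a proper variety, the cohomology has dimension $0$ by Scholze's finiteness theorem \cite{Sch}. This forces the Hodge and Newton polygons to have the same endpoints, and leads to Fontaine's conjecture $C_{\rm st}$. For a smooth dagger variety with finite dimensional de Rham cohomology, they show that pro-\'etale cohomology is a BC up to torsion $\B_\dr^+$-modules. Their version of $C_{\rm st}$ then amounts to saying that the heights are the Betti numbers. They prove it in many cases; Colmez, Nizio{\l} and Shao \cite{CNS} have recently shown that it fails in general.

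\subsection{Local systems}
With coefficients, BC's of positive dimension already appear on proper varieties, because a $\Q_p$-local system $\L$ on an analytic space has a $\Z_p$-lattice only locally. For example, on the Tate curve $\mathbf G_m/p^{\Z}$, the local system of rank $1$ with monodromy $p$ has $H^0=0$ and $H^1\simeq H^2\simeq C$ (an example of Scholze, see \cite[\S1.1]{LNRZ}). Ansch\"utz--Le Bras--Mann \cite{ALBM} and Li--Nizio{\l}--Reinecke--Zavyalov \cite{LNRZ} proved that, for proper $X$, the groups $H^i(X,\L)$ always come from BC's $\H^i(X,\L)$. Our main result computes their Euler characteristic. Put $\chi(X)=\sum_i(-1)^i\dim_{\Q_p}H^i(X,\Q_p)$.

\begin{theorem}\label{main}
Let $X$ be a proper rigid analytic variety over $C$, and let $\L$ be a $\Q_p$-local system of rank $n$ on $X$. Then
$$\sum_i(-1)^i\,{\rm Dim}\,\H^i(X,\L)=\big(0,\ n\,\chi(X)\big).$$
\end{theorem}

\begin{remark}
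(i) The two coordinates on the left are the degree and the rank of a perfect complex $\sH_X(\L)$ on the Fargues--Fontaine curve. The rank can be read on one fiber, and for smooth $X$ it was computed in this way by Hansen (see \cite[\S1.2]{LNRZ}). The new statement is the vanishing of the degree, which no single fiber detects. Poincar\'e duality shows only that the degree changes sign when $\L$ is replaced by its dual.

(ii) The vanishing of the degree is the form that the equality of the endpoints of the Hodge and Newton polygons takes for arbitrary coefficients, when neither polygon is available.

(iii) The theorem concerns the alternating sum only. The example above shows that the individual dimensions need not vanish, and we do not determine them.
\end{remark}

\begin{corollary}\label{cor}
Let $X$ be smooth, proper and connected over $C$.

{\rm (i)} If $H^i(X,\L)$ is finite dimensional over $\Q_p$ for all even $i$, or for all odd $i$, then it is so for all $i$, and $H^i(X,\L)\otimes\B_\dr^+\simeq H^i(X,\L\otimes\BB_\dr^+)$.

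{\rm (ii)} Let $\sE$ be a vector bundle on the relative Fargues--Fontaine curve of $X$, with constant Harder--Narasimhan polygon. The degree and the rank of its cohomology complex are $\chi(X)$ times those of a geometric fiber of $\sE$.

{\rm (iii)} Let $f:X'\to S$ be a smooth proper morphism of rigid varieties over $K$ or $C$, and let $\L$ be a $\Q_p$-local system on $X'$. The determinant of the direct image of $\L$ on the relative curve of $S$ comes from a $\Q_p$-local system of rank $1$ on $S$.
\end{corollary}

\subsection{Period isomorphisms}
Since the conjecture of \cite{CN} fails, de Rham cohomology has to be extracted from the pro-\'etale complex rather than from its cohomology groups. This is done in \cite{CGLN} for cohomology with compact support, using derived homomorphisms into period sheaves. The usual cohomology of non-quasi-compact varieties is left open there and in \cite[\S1]{CNS}, because of difficulties with duals of Fr\'echet spaces. We observe that no duals are needed if one uses homomorphisms \emph{from} BC's. This is a different formulation; we do not prove the contravariant one.

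Let $U_m$ be the Galois representation spanned by the $(\log t)^j$ with $0\le j<m$, and put $\mathbb U_{-r}=\BB_\dr^+/(F^r+\Q_p)$. Let $\B$ be the ring of functions on the space $Y$ of \S\ref{curve}, and $\B_{\log}=\B[\log[p^\flat]]$.

\begin{theorem}\label{period}
Let $f:X\to{\rm Spa}\,K$ be a smooth, separated, equidimensional rigid analytic variety, countable at infinity.

{\rm (i)} Let $\L$ be a de Rham $\Q_p$-local system on $X$, with filtered connection $\sE$. For $a\in\Z$,
$$F^a\rg_\dr(X,\sE)\simeq\colim_m\RHom_{{\rm Spd}\,K}\big(\BB_\dr/F^{-a},\ {\rm R}f_*\L\otimes U_m\big)[1].$$

{\rm (ii)} There is a Galois equivariant quasi-isomorphism
$$\big[\rg_{\rm HK}(X_C)\otimes^{\square}\B_{\log}[\tfrac1t]\big]^{N=0,\varphi=1}\simeq\colim_r\RHom_{{\rm Spd}\,C}\big(\mathbb U_{-r},\ {\rm R}f_*\Q_p\big)[1].$$
\end{theorem}
For proper $X$, part (ii) is the form of $C_{\rm st}$ that computes $H^i(X_C,\Q_p)\otimes\B_{\rm cris}^{\varphi=1}$. The proof of Theorem \ref{period} is short, given \cite{ALB,Bos,Sch}, and is independent of that of Theorem \ref{main}.

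\subsection{Proofs}
If $\L$ has a lattice, then $\sH_X(\L)$ extends to the point of characteristic $p$ of ${\rm Spa}\,\ainf$, and so has degree $0$. The proof of Theorem \ref{main} makes this argument local on the Berkovich space $T$ of $X$. There are three steps.

$\bullet$ The map $\L\mapsto\deg\sH_X(\L)$ extends to the global sections over $T$ of the \emph{sheafified} $K$-theory of local systems. It vanishes on all classes that come from the sheafified $K$-theory of lattices (Chapter \ref{index}).

$\bullet$ Up to torsion, the obstruction to coming from lattices lies in $H^1(T,\sR)$, where $\sR$ is a sheaf of Brauer characters. Every obstruction is also that of a class $\{p\}z$, where $\{p\}\in K_1(\Q_p)$ and $z$ is a class of degree $-1$ made of local systems with finite monodromy (Chapter \ref{brauer}).

$\bullet$ The degree of $\{p\}z$ is an integer attached to $z$ through the circle $Y/\varphi^\Z$. Away from $\infty$, the cohomology of a dagger affinoid is finite, by the Hyodo--Kato comparison theorem. So this integer comes from $K_{-1}$ of a category with a bounded $t$-structure, and it is $0$ (Chapter \ref{end}).

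The use of Brauer characters for Euler characteristics goes back to Deligne \cite{Ill}. Making an index local in $K$-theory is the method of Dwyer--Weiss--Williams \cite{DWW}, and of Clausen--Scholze \cite{CS} in complex geometry. We use the framework of Efimov \cite{Ef1,Ef2}. The analytic input is Scholze's version of the Cartan--Serre argument \cite[\S5]{Sch}.

\subsubsection*{Notation and conventions}
Cohomology is taken on the $v$-site; for the sheaves we use, it agrees with pro-\'etale cohomology. Categories are stable $\infty$-categories, and tensor products, quotients and completions are derived. We write $K(-)$ for non-connective $K$-theory and $\sD_\square(A)$ for the category of $A$-modules in solid abelian groups. The condensed complex $S\mapsto\rg(W\times S,-)$ is denoted by $\urg(W,-)$. For a $\Q_p$-linear category $\sC$, the automorphism $p$ of the identity functor defines a map $\{p\}:\Sigma K(\sC)\to K(\sC)$. It is the product with the class of $p$ in $K_1(\Q_p)$, and it commutes with $\Q_p$-linear functors.

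\section{Review of the curve and of continuous $K$-theory}
This chapter lists the results that we quote, and constructs a determinant on continuous $K$-theory.

\subsection{The Fargues--Fontaine curve}\label{curve}
Put $\varpi=[p^\flat]$, so that $\ainf/(p,\varpi)=\O_C/p$. Inside ${\rm Spa}\,\ainf$, let $\sY=\{\varpi\ne0\}$ and $Y=\{p\varpi\ne0\}$, and put $\FF=Y/\varphi^\Z$. For a compact interval $I\subset[0,\infty[$ with rational endpoints, $I\neq\{0\}$, let $Y_I={\rm Spa}\,\B_I$ be the locus where $v(\varpi)/v(p)\in I$. We use the following facts.

$\bullet$ The $Y_I$ are stably uniform, and $\B_I$ is a principal ideal domain if $0\notin I$ \cite{FF,SW}.

$\bullet$ A $\varphi$-equivariant line bundle on $\sY$ gives a line bundle of degree $0$ on $\FF$ \cite[Lecture 12]{SW}.

$\bullet$ The Berkovich space of $Y$ retracts by deformation onto the half-line of Gauss norms \cite[\S5.4]{KL}. Hence $H^1(\FF,\Z)=H^1(\varphi^\Z,\Z)=\Z$.

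\begin{theorem}\label{fini}{\rm (\cite{ALBM}, \cite[\S\S1.1, 1.2]{LNRZ})}
Let $f:X\to{\rm Spa}\,C$ be proper. The sheaves $\H^i(X,\L)={\rm R}^if_*\L$ are BC's, and they vanish for $i>2\dim X$. If $X$ is smooth, the complexes $\rg(X,\L\otimes\BB_I)$ with their Frobenius define a perfect complex $\sH_X(\L)$ on $\FF$, whose hypercohomology BC's are the $\H^i(X,\L)$.
\end{theorem}
A coherent sheaf on $\FF$ satisfies ${\rm Dim}\,\H^0-{\rm Dim}\,\H^1=(\deg,\rk)$. For smooth $X$ it follows that
\begin{equation}\label{EP}
\sum_i(-1)^i\,{\rm Dim}\,\H^i(X,\L)=\big(\deg\sH_X(\L),\ \rk\sH_X(\L)\big).
\end{equation}

The next result is the version on the curve of the basic comparison theorem used in \cite{CN}.
\begin{theorem}\label{HK}{\rm (Bosco \cite[\S4]{Bos}; Grosse-Kl\"onne \cite{GK} for the finiteness)}
Let $W$ be a smooth dagger affinoid over $C$, presented by affinoids $W_h$, and let $0\notin I$. The solid complex $\colim_h\urg(W_h,\BB_I)[\frac1t]$ is a perfect complex of $\B_I[\frac1t]$-modules.
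\end{theorem}
Indeed, Bosco identifies it with $[\rg_{\rm HK}(W)\otimes\B_I[\log[p^\flat],\frac1t]]^{N=0}$; his d\'ecalage functor $L\eta_t$ disappears once $t$ is inverted. Moreover $\rg_{\rm HK}(W)$ is finite dimensional.

\subsection{Dualizable categories}
We refer to \cite{Ef1}. In a dualizable category $\sD$, a morphism $M\to N$ is \emph{compact} if its composite with any map from $N$ to a filtered colimit factors through a finite stage. The compact morphisms are exactly those killed by a certain exact functor, the one to the Calkin category. A colimit preserving functor is \emph{strongly continuous} if it preserves compact morphisms. It suffices to check this on the transition maps of filtered systems which have compact transition maps and whose colimits generate the source. Efimov's spectrum $\Kc(\sD)$ is functorial for strongly continuous functors, and $\Kc({\rm Ind}\,\sC)=K(\sC)$.

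\begin{lemma}\label{ghost}
Let $M_0\to\dots\to M_k$ be maps of objects filtered in $k$ steps. If an exact functor kills the graded pieces of each of these maps, it kills the composite.
\end{lemma}
\begin{proof}
Apply the functor. The first map is zero on the top quotient, so it lifts to the subobject of $M_1$ filtered in $k-1$ steps. Conclude by induction.
\end{proof}

Let $T$ be a compact Hausdorff space and $\sC$ a presheaf of small stable categories on $T$. Let $\sK(\sC)$ be the sheaf of spectra associated to $U\mapsto K(\sC(U))$. Let $\int\sC$ be the category of pairs $(U,P)$ with $P\in\sC(U)$; a map $(U,P)\to(U',P')$ is an inclusion $U\subset U'$ together with a map $P\to P'|_U$.

\begin{definition}\label{cosheaf}
A \emph{compact cosheaf} on $\sC$ with values in a dualizable category $\sD$ is a functor $F:\int\sC\to\sD$ such that, for all $(U,P)$:

(a) $F(U,-)$ is exact;

(b) $U'\mapsto F(U',P)$ is a cosheaf on $U$;

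(c) each point of $U$ has a neighborhood $U_0$ such that $F(U_1,P)\to F(U_2,P)$ is compact whenever $U_1\Subset U_2\subset U_0$.
\end{definition}

\begin{proposition}\label{local}
A compact cosheaf induces a map $\Gamma(T,\sK(\sC))\to\Kc(\sD)$, functorial in $(\sC,\sD,F)$. It sends the class of $P\in\sC(T)$ to the class of the compact object $F(T,P)$.
\end{proposition}
\begin{proof}
By \cite[Th.~0.2 and \S6]{Ef1}, the category ${\rm Shv}(T,{\rm Ind}\,\sC)$ is dualizable and its continuous $K$-theory is $\Gamma(T,\sK(\sC))$, compatibly with the maps from $K(\sC(T))$. This category is generated by the extensions by zero $P_U$, and $P_{U_1}\to P_{U_2}$ is compact if $U_1\Subset U_2$.

The category of presheaves is freely generated under colimits by $\int\sC$, subject to exactness in $P$. Sheaves are obtained from it by inverting the \v Cech maps. So (a) and (b) give a colimit preserving functor $P_U\mapsto F(U,P)$ on sheaves. The objects $P_{U_2}=\colim_{U_1\Subset U_2}P_{U_1}$, with $U_2$ as in (c), generate. Hence the functor is strongly continuous, and we apply $\Kc$ to it.
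\end{proof}

\subsection{Nuclear modules and the determinant}
A map $M\to N$ in $\sD_\square(A)$ is \emph{trace class} if it comes from an element of $\pi_0(M^\vee\otimes^\square N)(*)$, where $M^\vee$ is the internal dual. This property is stable under base change. The category $\Nuc(A)$ is generated under colimits by the sequential colimits along trace class maps.

\begin{theorem}\label{nuc}{\rm (Clausen--Scholze, Andreychev \cite{And}, Efimov \cite{Ef2})}
Let $A$ be a complete Tate ring, with ring of definition $A_0$ and pseudo-uniformizer $\varpi\in A_0$. Then $\Nuc(A)$ is dualizable, its compact objects are the perfect complexes, and its trace class maps are compact. The spectrum $\Kc(A):=\Kc(\Nuc(A))$ fits in a natural cofiber sequence
$$K(A_0\ {\rm on}\ \varpi)\to\lim_mK(A_0/\varpi^m)\to\Kc(A),$$
which receives a map from the localization sequence of $A_0\to A$.
\end{theorem}

Let $V$ range over the rational subsets of the $Y_{[0,r]}$. They form a basis of $\sY$ stable under $\varphi$.

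\begin{lemma}\label{stalk}
The sheaf of spectra associated to $V\mapsto\Kc(\O(V))$ has no negative homotopy sheaves. The map $K(\O)\to\Kc(\O)$ is an isomorphism on the homotopy sheaves $\pi_0=\Z$ and $\pi_1=\O^\times$.
\end{lemma}
\begin{proof}
Take $A_0=\O^+(V)$. For $i\le0$, the group $K_i(A_0/\varpi^m)$ does not depend on $m$. If an ideal $J$ lies in the radical of a commutative ring $R$, then $K_1(R,J)=1+J$. Hence the transition maps are surjective on $K_1$ and $K_2$, and $\lim_mK_1(A_0/\varpi^m)=K_1(A_0)$. So $\pi_i\lim_mK(A_0/\varpi^m)$ is $K_i(A_0)$ for $i=0,1$, and $K_i(A_0/\varpi)$ for $i<0$.

Now pass to the colimit over the neighborhoods of a point $y$. The ring $\O_y^+$ has the same $\varpi$-adic completion as the valuation ring $k(y)^+$. So the stalk of $K(\O^+\ {\rm on}\ \varpi)$ is the fiber of $K(k(y)^+)\to K(k(y))$. Valuation rings have no negative $K$-groups \cite{KM}. Applying this to $k(y)^+$ and to $k(y)^+/\sqrt{\varpi}$, we see that the first two terms of the sequence in Theorem \ref{nuc} have connective stalks. Hence so does the third, and the five lemma gives the second claim.
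\end{proof}

For $Z=\sY$ or $Y$, put $\KK(Z)=\big(\lim_{V\subset Z}\Kc(\O(V))\big)^{h\varphi}$. By the lemma, the truncation $\tau_{\le1}$ of the sheaf $\Kc(\O)$ is the sheaf of graded line bundles, and its truncation $\tau_{\le0}$ is $\Z$. We obtain homomorphisms
$$\det:\pi_0\KK(Y)\to{\rm Pic}(\FF),\qquad\rk:\pi_{-1}\KK(Y)\to H^1(\FF,\Z).$$
We write $\deg$ for the degree of $\det$. On perfect complexes it is the usual degree.

\begin{proposition}\label{det}
{\rm (i)} The map $\deg$ vanishes on the image of $\pi_0\KK(\sY)$.

{\rm (ii)} If $w\in\pi_{-1}\KK(Y)$ and $\rk w=0$, then $\deg(\{p\}w)=0$.
\end{proposition}
\begin{proof}
(i) The determinant of such a class extends to a $\varphi$-equivariant line bundle on $\sY$.

(ii) On $\FF$, consider $\{p\}:\Sigma\Kc(\O)\to\tau_{\le1}\Kc(\O)$. Its source is $1$-connective and its target is $1$-truncated. So it factors through the map $\Sigma\Z\to\Sigma\O^\times$ that sends $1$ to $p$. Thus $\det(\{p\}w)$ is the image of $\rk w$ under $H^1(\FF,\Z)\to H^1(\FF,\O^\times)$.
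\end{proof}

\section{The index map}\label{index}
From now until \S\ref{sing}, $X$ is smooth and proper over $C$, of dimension $d$. We show that cohomology with compact support is a compact cosheaf.

\subsection{Local systems on the Berkovich space}
The Berkovich space $T$ of $X$ is compact Hausdorff, locally connected and finite dimensional \cite{Ber}. For $U\subset T$ open, let $X_U\subset X$ be its preimage. A \emph{lisse sheaf} on $X_U$ is given, on each connected component, by a continuous representation of the profinite fundamental group on a finitely generated $\Z_p$-module. It is a \emph{lattice} if it is torsion free. We consider three presheaves
$$\sC^\fin\to\sC^+\to\sC.$$
Their values on $U$ are the bounded derived categories of the following abelian categories of sheaves on $X_U$: lisse sheaves with finite monodromy on each component, all lisse sheaves, and $\Q_p$-local systems. Every $\Q_p$-local system has a lattice locally on $T$ \cite[\S4]{dJ}. We abbreviate the sheaves of $K$-theory to $\sK^\fin\to\sK^+\to\sK$.

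For $P$ in one of these categories over $U$, and $U'\subset U$ open, set
$$\sG_P(U')=\urg\big(X_{U'},P\otimes_{\Z_p}\Ainf[\tfrac1\varpi]\big)\in\sD_\square(\ainf).$$
For $D\subset U$ compact, let $\sG_P(D)$ be the colimit over the open neighborhoods of $D$. Let $F(U,P)$ be the sections of the sheaf $\sG_P$ with compact support in $U$. This is a functor of $(U,P)$, with a bijective semilinear Frobenius. It satisfies (a) of Definition \ref{cosheaf}, and it satisfies (b) by Verdier duality \cite[\S5.5.5]{HA}. If $E\subset D$ are compact and $D\setminus E$ is open in $U$, then
\begin{equation}\label{fib}
F(D\setminus E,P)={\rm fib}\big(\sG_P(D)\to\sG_P(E)\big).
\end{equation}

\subsection{Restriction maps are trace class}
A \emph{chart} is an affinoid $W_0\subset X$ with an \'etale map to the $d$-dimensional torus which is a composite of rational embeddings and finite \'etale maps. Each point of $T$ has a basis of neighborhoods consisting of charts \cite[Lemmas 5.2, 5.3]{Sch}.

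Let $W$ be a rational subset of $W_0$ contained in the interior of $W_0$. A \emph{thickening} of $W$ is a fundamental system of rational neighborhoods $W(\epsilon)$, indexed by small rational numbers $\epsilon>0$, such that $W(\epsilon)$ lies in the interior of $W(\epsilon')$ for $\epsilon<\epsilon'$. One obtains a thickening by relaxing the inequalities that define $W$. Finite intersections of thickenings are thickenings.

\begin{proposition}\label{trace}
Let $\Lambda$ be a lattice on $W_0$, and let $\epsilon<\epsilon'$.

{\rm (i)} The map $\urg(W(\epsilon'),\Lambda\otimes\Ainf)\to\urg(W(\epsilon),\Lambda\otimes\Ainf)$ becomes trace class over $\ainf[\frac1\varpi]$.

{\rm (ii)} We have $\urg(W(\epsilon),\Lambda\otimes\Ainf)\otimes^\square_{\ainf}\B_I\simeq\urg(W(\epsilon),\Lambda\otimes\BB_I)$.
\end{proposition}
\begin{proof}
Let $\mathfrak m=\bigcup_n\varpi^{1/p^n}\ainf$. Let $M(\epsilon)$ be the $(p,\varpi)$-adic completion of $\mathfrak m\otimes\urg(W(\epsilon),\Lambda\otimes\Ainf)$. It differs from $\urg(W(\epsilon),\Lambda\otimes\Ainf)$ by a complex killed by $\varpi$. Its reduction modulo $(p,\varpi)$ is the discrete complex
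$$\overline M(\epsilon)=\mathfrak m_C\otimes_{\O_C}\rg(W(\epsilon),\Lambda/p\otimes_{\F_p}\O^+/p).$$

$\bullet$ \emph{Step 1: boundedness.} Let $W_\infty\to W(\epsilon)$ be the perfectoid $\Z_p^d$-cover given by the chart. By \cite[Lemma 4.12]{Sch}, $\overline M(\epsilon)$ is the Koszul complex, in degrees $[0,d]$, of $\mathfrak m_C\otimes N$, where $N$ is almost finite projective over $\O^+(W_\infty)/p$. The module $\mathfrak m_C\otimes N$ is flat over $\O_C/p$. It is countable, as $\O_C/p$ is. So it has projective dimension $\le1$. It follows that the complete complexes $M(\epsilon)$ and $M(\epsilon)^\vee$ are bounded above, since their reductions are.

The solid tensor product of two bounded above complete complexes is complete \cite[\S2.12]{Man}, \cite[App.~A]{Bos}. This gives (ii). Indeed, if $A_I$ is a ring of definition of $\B_I$, then $\BB_I=(\Ainf\widehat\otimes A_I)[\frac1\varpi]$. The map $M(\epsilon)\otimes^\square A_I\to\urg(W(\epsilon),\Lambda\otimes\Ainf\widehat\otimes A_I)$ is an almost isomorphism, as one sees on the Koszul complexes modulo $(p,\varpi)$.

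$\bullet$ \emph{Step 2: for $\eta\in\mathfrak m_C$, the map $\eta\cdot{\rm res}:\overline M(\epsilon')\to\overline M(\epsilon)$ factors through a perfect complex.} By \cite[Lemma 5.6]{Sch}, the image of $H^i({\rm res})$ is almost finitely generated. It is then almost finitely presented \cite[\S2]{Sch}. So any multiple of $H^i({\rm res})$ by an element of $\mathfrak m_C$ factors through a finitely presented $\O_C/p$-module.

The ring $\O_C/p$ is coherent, so the bounded complexes with finitely presented cohomology form a stable subcategory. Using intermediate radii, write $\eta\cdot{\rm res}$ as a composite of $d+1$ maps of the same kind. Apply Lemma \ref{ghost} to the canonical filtration and to the quotient by this subcategory. We find that $\eta\cdot{\rm res}$ factors through a pseudo-coherent complex. Now $\overline M(\epsilon)$ is a bounded complex of flat modules, hence a filtered colimit of perfect complexes of uniformly bounded amplitude. Any map to it from a pseudo-coherent complex factors through one of them.

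$\bullet$ \emph{Step 3: lifting.} Put $M=M(\epsilon')$. For $N=M(\delta)$, put
$$Q(N)={\rm cofib}\big((M^\vee\otimes^\square N)(*)\to\RHom(M,N)\big).$$
This complex is complete by Step 1. Its reduction is the cofiber of $\overline M^\vee\otimes\overline N\to\RHom(\overline M,\overline N)$. That is a functor of $\overline N$ which vanishes on perfect complexes. By Step 2, each map $\varpi^{1/m}{\rm res}:M(\delta')\to M(\delta)$ with $\delta<\delta'$ induces zero on $Q/(p,\varpi)$.

The map $\varpi\cdot{\rm res}$ is a composite of $m$ such maps, for every $m$. By Lemma \ref{ghost} with $m=a^2$, it induces zero on $Q/(p^a,\varpi^a)$ for every $a$. So it induces zero on the two outer terms of the Milnor sequence for $\pi_0Q$. Hence $\varpi^2{\rm res}$, being a composite of two such maps, induces zero on $\pi_0Q$. Applying this to the class of ${\rm id}_M$, we see that $\varpi^2{\rm res}:M(\epsilon')\to M(\epsilon)$ is trace class.
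\end{proof}

\subsection{Construction of the index}
\begin{proposition}\label{compact}
For each $V$, the functor $F_V=F\otimes^\square_{\ainf}\O(V)$ is a compact cosheaf on $\sC^+$ with values in $\Nuc(\O(V))$. If $V\subset Y$, the same holds on $\sC$.
\end{proposition}
\begin{proof}
We must check nuclearity and condition (c). Both are local. Both are stable under cones in $P$; for (c), insert an intermediate open set and use Lemma \ref{ghost}. On a connected open set, a torsion lisse sheaf is a quotient of a permutation lattice, so lattices generate. We may thus assume that $P$ is $\Lambda$ or $\Lambda[\frac1p]$, with $\Lambda$ a lattice on a chart $W_0$. Let $U_0$ be the interior of $W_0$, and write $\sG$ for $\sG_P\otimes^\square\O(V)$.

Call \emph{domain} a finite union of rational subsets of $W_0$ contained in $U_0$. If $W$ is one such rational subset, $\sG(W)$ is a sequential colimit along trace class maps by Proposition \ref{trace}, so it is nuclear. If $D$ is a domain, $\sG(D)$ is a finite \v Cech limit of such complexes, so it is nuclear too. If a domain $D'$ is a neighborhood of $D$, then $\sG(D')\to\sG(D)$ is compact. Indeed, it factors through arbitrarily many successive thickenings of the \v Cech complex of $D$, and we apply Proposition \ref{trace} and Lemma \ref{ghost}.

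Let $U_1\Subset U_2\subset U_0$. Choose domains $D_0\supset D_1\supset D_2$ in $U_2$, each a neighborhood of the next, with $\overline{U_1}$ in the interior $D_2^\circ$ of $D_2$. Choose domains $E_0'\supset E_1'\supset E_2'$, each a neighborhood of the next, that contain $D_0\setminus D_2^\circ$ and are disjoint from $\overline{U_1}$. Put $E_j=E_j'\cap D_j$. The sets $O_j=D_j\setminus E_j=D_2^\circ\setminus E_j'$ are open, and
\begin{equation}\label{inter}
U_1\subset O_0\subset O_1\subset O_2\Subset U_2.
\end{equation}
By \eqref{fib}, the $F_V(O_j,P)$ are nuclear. By \eqref{fib} and Lemma \ref{ghost}, the map $F_V(O_0,P)\to F_V(O_2,P)$ is compact. This proves (c). Finally, $F_V(U_2,P)$ is a filtered colimit of complexes $F_V(O_0,P)$, so it is nuclear.
\end{proof}

The $F_V$ are all obtained by base change from the single $\varphi$-equivariant functor $F$. So Proposition \ref{local} gives compatible maps
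$$\ind:\Gamma(T,\sK^+)\to\KK(\sY),\qquad\ind:\Gamma(T,\sK)\to\KK(Y),$$
and the second one commutes with $\{p\}$. By Proposition \ref{trace}(ii) and a finite covering of $T$, we have $F(T,\L)\otimes^\square\B_I\simeq\urg(X,\L\otimes\BB_I)$. Therefore
\begin{equation}\label{degind}
\deg\ind[\L]=\deg\sH_X(\L).
\end{equation}

\section{The $K$-theory of local systems}\label{brauer}
In this chapter we compare $\sK$ with $\sK^+$. Since $T$ is compact and finite dimensional, isomorphisms of sheaves of spectra on $T$ can be tested on stalks, and $\Gamma(T,-)$ commutes with filtered colimits.

\subsection{The obstruction to having a lattice}
Let $\sR$ be the sheaf associated to
$$U\mapsto K_0(\F_p\text{-local systems on }X_U)\otimes\Q.$$
Let $\sK^{\rm tor}$ be the fiber of $\sK^+\to\sK$, with boundary map $\partial:\sK\to\Sigma\sK^{\rm tor}$. The derived tensor product with $\Z/p$ gives a map ${\rm red}:\sK^\fin\to\sK^{\rm tor}$. The boundary of $\{p\}$ in the localization sequence of $\Z_p$ is $\pm[\Z/p]$. Since localization sequences are compatible with products,
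\begin{equation}\label{bord}
\partial(\{p\}z)=\pm\,{\rm red}(z)\quad\text{for }z\in\pi_*\Gamma(T,\sK^\fin).
\end{equation}

\begin{lemma}\label{tor}
The sheaf $\sK^{\rm tor}\otimes\Q$ is $\sR$, placed in degree $0$.
\end{lemma}
\begin{proof}
We compute stalks, using connected neighborhoods. As lattices exist locally, the category of germs of $\Q_p$-local systems is the quotient of the category of germs of lisse sheaves by the torsion ones. These are filtered colimits of noetherian abelian categories, so they have no negative $K$-groups. By Quillen's localization and d\'evissage theorems, a stalk of $\sK^{\rm tor}$ is a filtered colimit of spectra $K({\rm Rep}_{\F_p}G)$, with $G$ finite. Each of these is a finite sum of $K$-theory spectra of finite fields, whose higher homotopy groups are finite.
\end{proof}

\subsection{Lifting Brauer characters}
\begin{proposition}\label{lift}
The map ${\rm red}:\pi_{-1}\Gamma(T,\sK^\fin)\otimes\Q\to H^1(T,\sR)$ is surjective.
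\end{proposition}
\begin{proof}
For $N\geq1$, define $\sR_N$ like $\sR$, using only local systems whose monodromy group has exponent dividing $N$. Since $H^1(T,\sR)=\colim_NH^1(T,\sR_N)$, we may fix $N$. Put $E=\Q_p(\mu_N)$.

Consider the groupoid of pairs $(\pi,\psi)$, where $\pi:X'\to X_U$ is finite \'etale and $\psi$ is a $\mu_N$-torsor on $X'$. It is symmetric monoidal under disjoint union. Let $\sS$ be the sheaf of spectra associated to its group completion. The functor $(\pi,\psi)\mapsto\pi_*\O_E(\psi)$ defines a map $\sS\to\sK^\fin$.

For connected $U$, the groupoid is freely generated by the connected pairs, and these have finite automorphism groups. By the Barratt--Priddy--Quillen theorem, its group completion is a sum of spectra $\Sigma^\infty_+BH$ with $H$ finite. Hence $\sS\otimes\Q$ is concentrated in degree $0$, and the induced map $H^1(T,\pi_0\sS\otimes\Q)\to H^1(T,\sR)$ factors through $\pi_{-1}\Gamma(T,\sK^\fin)\otimes\Q$. It therefore suffices to construct a map of sheaves $\sR_N\to\pi_0\sS\otimes\Q$ whose composite to $\sR$ is $[E:\Q_p]$ times the natural map.

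Let $G$ be a finite group of exponent dividing $N$. Let $R_E(G)$ be its ring of virtual characters, and let $R_+(G)$ be the free abelian group on the conjugacy classes of pairs $(H\subset G,\ \psi:H\to\mu_N)$. We use two additive maps.

$\bullet$ If $S$ is an $\F_p$-representation of $G$ with Brauer character $\beta$, then $g\mapsto\beta(g_{p'})$ lies in $R_E(G)$, where $g_{p'}$ is the prime-to-$p$ part of $g$. Its reduction modulo a uniformizer of $E$ is the scalar extension of $S$ to the residue field \cite[\S18.4]{Ser}.

$\bullet$ Boltje's canonical induction formula \cite{Bol} is a section $R_E(G)\to R_+(G)$ of the map $(H,\psi)\mapsto{\rm Ind}_H^G\psi$.

Both maps commute with pullback along arbitrary homomorphisms of groups. Applied to the finite quotients of the fundamental groups of the connected $X_U$, their composite defines a map of sheaves $\sR_N\to\pi_0\sS\otimes\Q$. If we regard the resulting virtual $\O_E$-lattice as a $\Z_p$-lattice and reduce it modulo $p$, we get $[E:\Q_p]\cdot S$, as required.
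\end{proof}

\begin{corollary}\label{decomp}
Let $\ell\in\pi_0\Gamma(T,\sK)$. There exist $m\ge1$, $\ell^+\in\pi_0\Gamma(T,\sK^+)$ and $z\in\pi_{-1}\Gamma(T,\sK^\fin)$ such that $m\ell=\ell^++\{p\}z$ in $\pi_0\Gamma(T,\sK)$.
\end{corollary}
\begin{proof}
By Lemma \ref{tor}, Proposition \ref{lift} and \eqref{bord}, we can find $m$ and $z$ with $\partial(m\ell-\{p\}z)=0$. Such a class comes from $\pi_0\Gamma(T,\sK^+)$.
\end{proof}

\section{The Euler characteristic formula}\label{end}
It remains to treat the class $z$. This is where the Hodge theory of non-proper varieties enters.

\subsection{Finite monodromy}
\begin{proposition}\label{vanish}
If $z\in\pi_{-1}\Gamma(T,\sK^\fin)$, then $\rk(\ind z)=0$ in $H^1(\FF,\Z)$.
\end{proposition}
\begin{proof}
Choose $a>0$ rational such that $t$ has no zero on $Y_J$, where $J=[a,a]$, and put $I=[a,pa]$. Restriction and Frobenius give two flat maps $\B_I[\frac1t]\to\B_J$ between principal ideal domains. Let $\sD$ be the equalizer of the two base change functors
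$$\sD_\square(\B_I[\tfrac1t])\rightrightarrows\sD_\square(\B_J).$$
Let $\sP\subset\sD$ be the full subcategory of objects that are perfect over $\B_I[\frac1t]$. These objects are compact, so ${\rm Ind}\,\sP$ is a full subcategory of $\sD$, stable under colimits. By flatness, $\sP$ has a bounded $t$-structure. Hence $K_{-1}(\sP)=0$, by a theorem of Antieau--Gepner--Heller \cite{AGH}.

The complexes $F'(U,P)=F(U,P)\otimes^\square\B_I[\frac1t]$, with their Frobenius, define a functor $\int\sC^\fin\to\sD$. We claim that it is a compact cosheaf with values in ${\rm Ind}\,\sP$.

On a small chart, the terms of $P[\frac1p]$ are direct summands of sheaves $\pi_*\Q_p$, with $\pi$ finite \'etale. If $W$ is a rational subset in the interior of the chart, the $\pi^{-1}W(\epsilon)$ present a smooth dagger affinoid. By Proposition \ref{trace}(ii) and Theorem \ref{HK}, the complex $\sG_P(W)\otimes^\square\B_I[\frac1t]$ is perfect. By \eqref{fib}, $F'(O_0,P)$ then lies in $\sP$ for $O_0$ as in \eqref{inter}. So each map $F'(U_1,P)\to F'(U_2,P)$ factors through an object of $\sP$, and $F'(U_2,P)$ is a filtered colimit of such objects. This proves the claim.

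Let $V\subset Y_I$ be the rational subset $\{|t|\ge|p|^m\}$. Take $m$ so large that $V$ contains $Y_J$, $Y_{[pa,pa]}$ and the segment of Gauss points that joins them. Then $F_V$ is a base change of $F'$. By the functoriality in Proposition \ref{local}, the image of $\ind z$ in
$$\pi_{-1}\,{\rm Eq}\big(\Kc(\O(V))\rightrightarrows\Kc(\B_J)\big)$$
comes from $K_{-1}(\sP)$, so it is $0$. Hence $\rk(\ind z)$ is in the kernel of
$$H^1(\FF,\Z)\to H^1\big({\rm Eq}(\rg(V,\Z)\rightrightarrows\rg(Y_J,\Z))\big).$$

This map is injective. Indeed, the generator of $H^1(\FF,\Z)=H^1(\varphi^\Z,\Z)$ goes to the class of $1$ in the cokernel of the difference of the two restrictions $H^0(V,\Z)\to H^0(Y_J,\Z)=\Z$. That difference is zero, because $Y_J$ and $Y_{[pa,pa]}$ lie in the same connected component of $V$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sing}
Assume first that $X$ is smooth. Write $m[\L]=\ell^++\{p\}z$ as in Corollary \ref{decomp}. By \eqref{degind},
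$$m\deg\sH_X(\L)=\deg(\ind\ell^+)+\deg(\{p\}\ind z).$$
The first term is $0$ by Proposition \ref{det}(i). The second is $0$ by Propositions \ref{vanish} and \ref{det}(ii). So $\deg\sH_X(\L)=0$. The theorem follows from \eqref{EP} and Hansen's formula $\rk\sH_X(\L)=n\chi(X)$ \cite[\S1.2]{LNRZ}.

In general we argue by induction on $\dim X$, and we may assume $X$ reduced. By \cite{Tem}, there is a proper map $X'\to X$, with $X'$ smooth, which is an isomorphism outside a nowhere dense closed subvariety $Z$ whose preimage $Z'$ is also nowhere dense. The map $X'\sqcup Z\to X$ is a $v$-cover, and $X'\times_XX'$ is $v$-covered by the diagonal and $Z'\times_ZZ'$. This gives a long exact sequence of BC's
$$\cdots\to\H^i(X,\L)\to\H^i(X',\L)\oplus\H^i(Z,\L)\to\H^i(Z',\L)\to\cdots,$$
and likewise for $\Q_p$. We conclude by the additivity of ${\rm Dim}$.\qed

\subsection{Proof of Corollary \ref{cor}}
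(i) Dimensions are $\ge0$, and a BC has dimension $0$ exactly when it is a finite dimensional $\Q_p$-vector space. This gives the first claim. By the classification of coherent sheaves on $\FF$, the cohomology sheaves of $\sH_X(\L)$ are then the trivial bundles $H^i(X,\L)\otimes\O$. The second claim follows by completing at $\infty$.

(ii) By \cite[\S\S7.4, 8.5]{KL}, $\sE$ has a Harder--Narasimhan filtration over $X$, and the fiberwise semistable bundles of slope $0$ are the local systems. So we may assume $\sE$ semistable of slope $\lambda$, and then $\sE\otimes\O(-\lambda)$ comes from a local system. By Theorem \ref{main} and the projection formula, the cohomology complex of $\sE$ has rank $\chi(X)\rk\sE$ and degree $\lambda\chi(X)\rk\sE$.

(iii) The direct image is a perfect complex, compatible with base change \cite{ALBM,LNRZ}. The degree of its determinant is locally constant on $S$, and it is $0$ at classical points by Theorem \ref{main}. A line bundle of degree $0$ comes from a local system \cite[\S8.5]{KL}.\qed

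\section{Pro-\'etale--to--de Rham comparison}
We prove Theorem \ref{period}. For a perfect complex $\sE$ on the relative curve, let $\tau\sE$ be the complex of $v$-sheaves given by its relative cohomology. Ansch\"utz and Le Bras \cite[\S3]{ALB} prove that $\tau$ is fully faithful over every perfectoid base. In particular the internal dual of $\tau\sE$ over $\Q_p$ is $\tau(\sE^\vee)$. By adjunction, for any $f:X\to S$ and any perfect $\sE$ on the curve of $S$,
\begin{equation}\label{adj}
\RHom_S(\tau\sE,{\rm R}f_*\L)\simeq\rg(X,\L\otimes\tau(\sE^\vee)).
\end{equation}
No finiteness assumption on $X$ is involved.

\subsection{De Rham cohomology}
Take $\sE=\O(b\infty)/\O(a\infty)$, with $b\geq a$. Then $\tau\sE=F^{-b}\BB_\dr/F^{-a}$ and $\tau(\sE^\vee)=(F^a\BB_\dr/F^b)[-1]$. Letting $b$ tend to infinity in \eqref{adj}, we get
$$\RHom_{{\rm Spd}\,K}(\BB_\dr/F^{-a},{\rm R}f_*\L\otimes U_m)[1]\simeq\rg(X,\L\otimes F^a\BB_\dr\otimes U_m).$$

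From now on $\sE$ is the filtered connection of $\L$, and $\nu$ is the projection from the pro-\'etale site to the \'etale site. By the Poincar\'e lemma \cite[\S\S6, 7]{Sch}, $\L\otimes F^a\BB_\dr$ is resolved by the sheaves $F^{a-j}(\sE\otimes\O\BB_\dr)\otimes\Omega^j$, for $0\le j\le d=\dim X$. By \cite[Prop.~6.16]{Sch}, the ${\rm R}^0\nu_*$ of such a sheaf is $F^{a-j}\sE\otimes\Omega^j$, the cup product with the logarithm of the cyclotomic character identifies it with the ${\rm R}^1\nu_*$, and the higher direct images vanish.

By d\'evissage, tensoring with $U_m$ does not change ${\rm R}^0\nu_*$, and $U_m\to U_{m+1}$ induces zero on ${\rm R}^1\nu_*$. Consider the cones of the maps
$$F^a(\sE\otimes\Omega^\bullet)\to{\rm R}\nu_*(\L\otimes F^a\BB_\dr\otimes U_m).$$
By Lemma \ref{ghost}, any $d+1$ consecutive transition maps between these cones compose to zero. This remains true after applying $\rg(X,-)$, which proves (i).

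\subsection{Hyodo--Kato cohomology}
For $r\geq1$, we have $\tau\O(-r\infty)=\mathbb U_{-r}[-1]$ and $\tau\O(r\infty)=[t^{-r}\BB]^{\varphi=1}$, where $\BB=\lim_I\BB_I$. So \eqref{adj} identifies the right-hand side of (ii) with $[\rg(X_C,\BB)[\frac1t]]^{\varphi=1}$.

The complex ${\rm R}\nu_*\BB$ on $X_C$ is bounded, so it differs from $L\eta_t{\rm R}\nu_*\BB$ by a complex killed by a power of $t$. Bosco's theorem \cite[Th.~4.1]{Bos} gives a natural quasi-isomorphism
$$\rg(X_C,L\eta_t{\rm R}\nu_*\BB)\simeq[\rg_{\rm HK}(X_C)\otimes^\square\B_{\log}]^{N=0},$$
compatible with Frobenius and with the Galois action. Inverting $t$ and taking $\varphi$-invariants proves (ii).\qed

\begin{thebibliography}{99}
\bibitem{And} G.~Andreychev, \emph{K-Theorie adischer R\"aume}. Thesis, Bonn, 2023.
\bibitem{ALB} J.~Ansch\"utz, A.-C.~Le Bras, \emph{A Fourier transform for Banach--Colmez spaces}. arXiv:2111.11116.
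\bibitem{ALBM} J.~Ansch\"utz, A.-C.~Le Bras, L.~Mann, \emph{A 6-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve}. arXiv:2412.20968.
\bibitem{AGH} B.~Antieau, D.~Gepner, J.~Heller, \emph{K-theoretic obstructions to bounded $t$-structures}. Invent. Math. {\bf 216} (2019).
\bibitem{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}. AMS, 1990.
\bibitem{Bol} R.~Boltje, \emph{A canonical Brauer induction formula}. Ast\'erisque {\bf 181--182} (1990).
\bibitem{Bos} G.~Bosco, \emph{Rational $p$-adic Hodge theory for rigid-analytic varieties}. arXiv:2306.06100.
\bibitem{CS} D.~Clausen, P.~Scholze, \emph{Condensed mathematics and complex geometry}. Lecture notes, 2022.
\bibitem{Col} P.~Colmez, \emph{Espaces de Banach de dimension finie}. J. Inst. Math. Jussieu {\bf 1} (2002).
\bibitem{CGLN} P.~Colmez, S.~Gilles, Z.~Li, W.~Nizio{\l}, \emph{$C_{\rm st}$-conjecture for compactly supported pro-\'etale cohomology}. arXiv:2611.11589.
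\bibitem{CN} P.~Colmez, W.~Nizio{\l}, \emph{On the cohomology of $p$-adic analytic spaces, II: The $C_{\rm st}$-conjecture}. arXiv:2108.12785.
\bibitem{CNS} P.~Colmez, W.~Nizio{\l}, X.~Shao, \emph{Period maps and the $C_{\rm st}$ conjecture}. arXiv:2611.27054.
\bibitem{dJ} A.~J.~de Jong, \emph{\'Etale fundamental groups of non-Archimedean analytic spaces}. Compositio Math. {\bf 97} (1995).
\bibitem{DWW} W.~Dwyer, M.~Weiss, B.~Williams, \emph{A parametrized index theorem for the algebraic K-theory Euler class}. Acta Math. {\bf 190} (2003).
\bibitem{Ef1} A.~Efimov, \emph{K-theory and localizing invariants of large categories}. arXiv:2405.12169.
\bibitem{Ef2} A.~Efimov, \emph{Localizing invariants of inverse limits}. Preprint, 2025.
\bibitem{FF} L.~Fargues, J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}. Ast\'erisque {\bf 406} (2018).
\bibitem{GK} E.~Grosse-Kl\"onne, \emph{Finiteness of de Rham cohomology in rigid analysis}. Duke Math. J. {\bf 113} (2002).
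\bibitem{Ill} L.~Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P.~Deligne)}. Ast\'erisque {\bf 82--83} (1981).
\bibitem{KL} K.~Kedlaya, R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}. Ast\'erisque {\bf 371} (2015).
\bibitem{KM} S.~Kelly, M.~Morrow, \emph{K-theory of valuation rings}. Compositio Math. {\bf 157} (2021).
\bibitem{LNRZ} S.~Li, W.~Nizio{\l}, E.~Reinecke, B.~Zavyalov, \emph{Poincar\'e duality for pro-\'etale $\Q_p$-local systems}. arXiv:2609.12110.
\bibitem{HA} J.~Lurie, \emph{Higher algebra}. 2017.
\bibitem{Man} L.~Mann, \emph{A $p$-adic 6-functor formalism in rigid-analytic geometry}. arXiv:2206.02022.
\bibitem{Sch} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}. Forum Math. Pi {\bf 1} (2013).
\bibitem{SW} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}. Ann. of Math. Studies {\bf 207}, 2020.
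\bibitem{Ser} J.-P.~Serre, \emph{Linear representations of finite groups}. Springer, 1977.
\bibitem{Tem} M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the non-embedded case}. Duke Math. J. {\bf 161} (2012).
\end{thebibliography}
\end{document}
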